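\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bfi}{\bfseries\itshape}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\setcounter{tocdepth}{1}

\title[Affine black holes and K3 surfaces]{Affine black holes, Levi-flat
hypersurfaces and rotation domains on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

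\begin{abstract}
We turn trapping regions of integral affine surfaces into holomorphic objects
on K3 surfaces. When the monodromy of the trap is hyperbolic, its horizon lifts
to a Levi-flat hypersurface which survives, as a topological hypersurface,
every small deformation of the complex structure. It follows that every K3
surface whose period plane contains no non-zero rational vector has a closed
topological Levi-flat hypersurface with dense leaves. In particular, a very
general quartic surface is cut by such a hypersurface into two Stein domains.
When the return map of the trap is trivial, we obtain rotation domains
instead. We construct automorphisms of positive entropy of projective K3
surfaces which have no dense orbit and whose Fatou sets occupy a fraction of
the volume arbitrarily close to one. This answers questions of McMullen and
Cantat.
\end{abstract}

\subjclass{14J28, 32V40, 37F80, 53A15}
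\keywords{integral affine structure, monodromy, K3 surface, Levi-flat
hypersurface, Fatou set}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with two kinds of subsets of K3 surfaces: closed Levi-flat
hypersurfaces, i.e., real hypersurfaces foliated by holomorphic curves, and
Fatou sets of automorphisms. Both are known to occur on non-projective K3
surfaces. In the projective case, to our knowledge, the following questions
have remained open.

- Does a general projective K3 surface, for instance a general quartic in
$\PP^3$, contain a closed Levi-flat hypersurface? Lequen \cite{Le} showed that
almost every K3 surface does, but the projective ones form a set of measure
zero.

- Must an automorphism of positive entropy of a projective K3 surface have a
dense orbit? Must its Fatou set be empty? These questions go back to McMullen
\cite{Mc} and Cantat \cite{Ca1,Ca2}; see also \cite{FT,To}.

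The horizon of Section \ref{sec:model} is suggested by the
\emph{affine black hole} of Ratiu, Wacheux and Zung
\cite{RWZ}. The base of a Lagrangian torus fibration of a K3 surface is a
sphere with a singular integral affine structure. They found that its
monodromy can be arranged so as to create a region which straight rays enter
but never leave, and they used this to disprove global convexity. Our two
constructions have affine pictures with loosely analogous traps. An integral affine surface $B$, with lattice
$\Lambda\subset TB$, defines a complex surface $TB/\Lambda$, and degenerating
K3 surfaces contain pieces which are close to this model. We describe each
trap in affine geometry and prove that its lift to $TB/\Lambda$
survives the passage to an actual K3 surface. The proof depends on
the monodromy of the trap, and this leads to two kinds of results.

\subsection*{Results for hyperbolic monodromy}\hfill

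$\bullet$ (Theorem \ref{thm:stability}, Proposition \ref{prop:convex})
\textit{Stability of the horizon}: The Levi-flat hypersurface lying over the
horizon of an affine annulus with hyperbolic monodromy persists, as an embedded
topological Levi-flat hypersurface, under all small deformations of the complex
structure. Both of its sides remain strongly pseudoconvex.

$\bullet$ (Theorem \ref{thm:K3}, Corollary \ref{cor:proj})
\textit{Levi-flat hypersurfaces in general projective K3 surfaces}: Every K3
surface whose period plane contains no non-zero rational vector has a closed
topological Levi-flat hypersurface with dense leaves and no invariant
transverse measure. Such hypersurfaces exist on an open dense subset of full
measure of every moduli space of polarized K3 surfaces.

This answers the first question for hypersurfaces of any H\"older class below
one. We make no claim about smooth hypersurfaces.

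\subsection*{Results for trivial monodromy}\hfill

$\bullet$ (Theorem \ref{thm:fatou})
\textit{Large Fatou sets on projective K3 surfaces}: For every $\epsilon>0$
there is a smooth real surface of degree $(2,2,2)$ in $(\PP^1)^3$ on which the
product of the three natural involutions has positive entropy, has no dense
orbit, and has a Fatou set which contains the real locus and all but a fraction
$\epsilon$ of the volume.

\subsection*{Organization of the paper}\hfill

Section \ref{sec:overview} places these results among earlier ones. Section
\ref{sec:model} introduces the affine model of a horizon and the analytic
setting. Section \ref{sec:local} proves the local stability of the horizon, and
Section \ref{sec:global} draws the global consequences for K3 surfaces. Section
\ref{sec:fatou}, which can be read independently, treats rotation domains.

\section{A brief overview of earlier work}\label{sec:overview}

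\subsection{Levi-flat hypersurfaces}\hfill

The classical examples are listed by Deroin and Dupont \cite{DD}. On an
elliptic K3 surface one can take the preimage of a circle. Ohsawa \cite{Oh}
found an example with strongly pseudoconvex complement in a Kummer surface.
Koike and Uehara \cite{KU1,KU2} glued K3 surfaces, including special projective
ones, along families of linear Levi-flat $3$-tori. Lequen \cite{Le} combined
their construction with Verbitsky's ergodic theory of periods \cite{Ve} to
reach almost every K3 surface, and we borrow this use of \cite{Ve} from him.
All of these examples in K3 surfaces carry an invariant transverse measure.

Our model hypersurface is the well-known hyperbolic torus bundle in an
Inoue--Hirzebruch surface \cite{In}, which is not K\"ahler. Canales Gonz\'alez
\cite{CG} proved that a real analytic, transversely affine Levi-flat
hypersurface in an algebraic surface has an invariant transverse measure. She
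conjectured that Levi-flat hyperbolic torus bundles in algebraic surfaces are
fibered by algebraic curves. Corollary \ref{cor:proj} shows that neither
statement extends to topological hypersurfaces. The link between
Inoue--Hirzebruch surfaces and K3 surfaces is due to Nakamura \cite{Nak} and
Looijenga \cite{Lo}. The corresponding smooth splittings of the K3 manifold
along torus bundles are studied in \cite{KKMM}. Our stability theorem is
analogous to the deformation of the limit circle of a Fuchsian group into a
quasicircle.

\subsection{Fatou sets}\hfill

McMullen \cite{Mc} constructed K3 automorphisms of positive entropy with Siegel
disks, and showed that Siegel disks never occur on projective K3 surfaces. The
work closest to Section \ref{sec:fatou} is that of Moncet \cite{Mo}. He used
the Arnold--Herman linearization theorem \cite{Ar,He} to obtain birational maps
of $\PP^1\times\PP^1$ whose Fatou set contains the real torus, and raised the
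same problem for automorphisms. Filip and Tosatti \cite{FT} found projective K3
surfaces on which certain canonical currents do not have full support, leaving
open the case of the currents of a single automorphism. The piecewise linear
dynamics on affine spheres which guides our construction was studied by Filip
\cite{Fi}.

\section{An affine annulus with a horizon}\label{sec:model}

\subsection{The horizon and its lift}\hfill

Let $\lambda=(3+\sqrt5)/2$. Let $\Lambda\subset\RR^2$ be the lattice of pairs
$(m,m')$, where $m\in\ZZ[(1+\sqrt5)/2]$ and $m'$ is its Galois conjugate. The
map $(y,y')\mapsto(\lambda y,\lambda^{-1}y')$ preserves $\Lambda$, so the
quotient $\mathcal A$ of the half-plane $\{y>0\}$ by this map is an integral
affine annulus. We call the closed straight line $\{y'=0\}$ its {\bfi horizon}.
The function $y'$ is affine along straight lines and the monodromy preserves
its sign. Hence a ray which crosses the horizon never comes back, as for the
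black hole of \cite{RWZ}, and each side of the horizon is convex.

Let $\HH$ be the upper half-plane. On $\HH\times\CC$ we use coordinates
$(z,w)$, and we put $y=\im z$ and $Q=y\im w$. The group $G$ of maps
\[
(z,w)\mapsto(\rho z+m,\ \rho^{-1}w+m'),\qquad \rho>0,\quad m,m'\in\RR,
\]
preserves $Q$ and the metric $y^{-2}|dz|^2+y^2|dw|^2$, and it is transitive on
each level set of $Q$. All $C^k$ norms on $\HH\times\CC$ refer to this metric.
Let $\Gamma\subset G$ be given by $\rho\in\lambda^{\ZZ}$ and
$(m,m')\in\Lambda$. Then
\[
V:=T\mathcal A/\Lambda=(\HH\times\CC)/\Gamma
\]
is a complex surface, whose complex structure we denote by $J_0$. The sets
$V_R=\{|Q|\le R\}$ are compact.

\begin{definition}
A \textbf{topological Levi-flat hypersurface} in a complex surface is an
embedded closed topological $3$-manifold with a continuous foliation whose
leaves are immersed holomorphic curves.
\end{definition}

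The preimage $M_0=\{Q=0\}$ of the horizon is a torus bundle over the circle. It
is Levi-flat, with leaves the images of $\HH\times\{s\}$, $s\in\RR$. The group
$\Gamma$ acts on the parameter $s$ through a dense group of translations and a
homothety. Therefore every leaf of $M_0$ is dense, and there is no invariant
transverse measure.

\subsection{The equation of the leaves}\hfill

Let $J$ be a complex structure on $V_3$ with $\|J-J_0\|_{C^3}\le\epsilon$, and
lift it to $\HH\times\CC$. In Sections \ref{sec:model} and \ref{sec:local},
$\epsilon$ is small and $C$ denotes absolute constants.

The $(1,0)$-forms of $J$ have a basis $\theta_1,\theta_2$ obtained from
$y^{-1}dz$ and $y\,dw$ by adding small combinations of their conjugates. The
graph of a function $w(z)$ is a $J$-complex curve if and only if
$\theta_1\wedge\theta_2$ vanishes on it. This is an equation in the
$G$-invariant quantities $p=y^2w_z$ and $q=y^2w_{\bar z}$, and for $J=J_0$ it
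reads $q=0$. By the implicit function theorem, it is satisfied if
\begin{equation}\label{eq:leaf}
y^2w_{\bar z}=E(z,w,y^2w_z),
\end{equation}
where $E$ is a $\Gamma$-invariant function on $\{|Q|\le3\}\times\{|p|\le1\}$
with $\|E\|_{C^3}\le C\epsilon$.

For a function $f$ on $\HH$ and a point $z=x+iy$, let $|f|_{k,z}$ be the
H\"older norm $C^{k,1/2}$ of $\zeta\mapsto f(x+y\zeta)$ on the disk
$|\zeta-i|\le1/2$. We use the Banach norms
\[
\|u\|=\sup_{z\in\HH}\,y\,|u|_{1,z},\qquad
\|f\|'=\sup_{z\in\HH}\,y^2|f|_{0,z}.
\]
We write $|du|$ for the operator norm of the real differential of $u$, and
$d(z,\zeta)$ for the distance of the metric $|dz|/y$.

\subsection{A one-sided Cauchy transform}\hfill

The monodromy singles out the end $y\to\infty$ of each leaf, where neighboring
leaves move apart. We solve $\bar\partial$ by a classical weighted Cauchy
kernel adapted to this end:
\[
Tf(z)=\int_{\HH}K(z,\zeta)f(\zeta)\,dA(\zeta),\qquad
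K(z,\zeta)=\frac1{\pi(z-\zeta)}
\Big(\frac{\zeta-\bar\zeta}{z-\bar\zeta}\Big)^{3}.
\]
As an operator from $(0,1)$-forms $f\,d\bar z$ to functions, $T$ commutes with
the maps $z\mapsto\rho z+m$.

\begin{lemma}\label{lem:T}
Assume that $\|f\|'<\infty$.

{\rm(i)} We have $(Tf)_{\bar z}=f$ and $\|Tf\|\le C\|f\|'$.

{\rm(ii)} Let $\mu$ be a positive function with
$\mu(\zeta)\le\mu(z)e^{d(z,\zeta)/2}$ for all $z,\zeta$. If
$y|f|_{0,z}\le\mu(z)$ for all $z$, then $y\,|dTf|_{0,z}\le C\mu(z)$ for all
$z$.
\end{lemma}

\begin{proof}
By equivariance it suffices to prove the estimates at the point $i$. Write
$f=f_1+f_2$ by means of a fixed cut-off, with $f_1$ supported in
$|\zeta-i|\le0.8$ and $f_2$ vanishing on $|\zeta-i|\le0.7$. The kernel $K$
differs from the Cauchy kernel by a smooth function which is holomorphic in
$z$. So $(Tf_1)_{\bar z}=f_1$, and the Schauder estimate for the Cauchy
transform gives both bounds for $Tf_1$.

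Put $\eta=\im\zeta$. For $|z-i|\le0.6$ and $\zeta$ in the support of $f_2$, the
kernel is holomorphic in $z$ and
\[
|K|\le C\eta^3(1+|\zeta|)^{-4},\qquad
|\partial_zK|\le C\eta^3(1+|\zeta|)^{-5}.
\]
In (i) we have $|f_2|\le\|f\|'\eta^{-2}$, and $\eta(1+|\zeta|)^{-4}$ is
integrable on $\HH$. In (ii), the inequality
$e^{d(i,\zeta)}\le(1+|\zeta|)^2/\eta$ gives
$|f_2|\le\mu(i)(1+|\zeta|)\eta^{-3/2}$, and $\eta^{3/2}(1+|\zeta|)^{-4}$ is
integrable on $\HH$. This bounds the holomorphic functions $Tf_2$ and
$\partial_zTf_2$, respectively, on $|z-i|\le0.6$. Cauchy's estimates finish the
proof.
\end{proof}

\section{Local stability of the horizon}\label{sec:local}

\subsection{The trapping lemma}\hfill

It is easy to deform each leaf separately. The difficulty is to keep the leaves
disjoint, since any two of them are asymptotic as $y\to0$. The next lemma says
that the difference $v$ of two leaves cannot escape from the cone
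$y|dv|\le|v|/2$, and therefore cannot vanish.

\begin{lemma}\label{lem:trap}
Let $\ell v=y^{-1}\alpha v+\beta v_z$, where $\alpha,\beta$ are functions on
$\HH$ with values in $\operatorname{End}_\RR(\CC)$, supported in $\{y\le2\}$,
with $|\alpha|_{0,z},|\beta|_{0,z}\le\epsilon$ for all $z$. Let $b$ be
supported in $\{y\ge1\}$, with $\|b\|'\le\epsilon$. If $\epsilon$ is small
enough, then the equation
\begin{equation}\label{eq:linear}
v=1+T(b+\ell v)
\end{equation}
has a unique solution with $\|v-1\|<\infty$, and this solution satisfies
\[
\|v-1\|\le C\epsilon,\qquad y|dv|\le C\epsilon|v|\quad\text{on }\HH.
\]
\end{lemma}

\begin{proof}
We have $\|\ell u\|'\le C\epsilon\|u\|$, and $\|\ell1\|'\le C\epsilon$ because
of the support of $\alpha$. So existence, uniqueness and the first estimate
follow from Lemma \ref{lem:T}(i) and the contraction principle.

\underline{Step 1}. Assume that $\alpha,\beta,b$ have compact support. For
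$\tau\in[0,1]$ let $v_\tau=1+Tf_\tau$ be the solution for the data
$\tau\alpha,\tau\beta,\tau b$, so that $f_\tau=\tau(b+\ell v_\tau)$. The
functions $f_\tau$ are supported in a fixed compact subset of $\HH$ and depend
continuously on $\tau$ in $C^{0,1/2}$. By the formula for $K$, the function
$v_\tau$ extends holomorphically across $\RR\cup\{\infty\}$, with
$v_\tau(\infty)=1$. Moreover, $v_\tau$ and $y\,dv_\tau$ depend continuously on
$\tau$ in the uniform norm.

Let $S$ be the set of those $\tau$ for which $y|dv_\tau|\le|v_\tau|/2$ on
$\HH$. It is closed and contains $0$. Take $\tau\in S$ and write $v=v_\tau$. By
Gronwall's inequality,
\begin{equation}\label{eq:tempered}
|v(\zeta)|\le|v(z)|\,e^{d(z,\zeta)/2},
\end{equation}
so $v$ has no zero in $\HH$. It has no zero on $\RR$ either: at a zero of order
$j\ge1$, the ratio $y|dv|/|v|$ would tend to $j$ along the vertical line. Thus
$|v|$ is bounded below, and
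\[
N:=\sup_{z\in\HH}\frac{y\,|dv|_{0,z}}{|v(z)|}
\]
is finite. We have $|v|_{0,z}\le C(1+N)|v(z)|$. Also, if $|b|_{0,z}\ne0$ then
$y\ge2/3$, and there $|v(z)|\ge1/2$ by the first estimate. Hence
\[
y|f_\tau|_{0,z}\le C\epsilon(1+N)|v(z)|\qquad\text{for all }z.
\]
By \eqref{eq:tempered}, Lemma \ref{lem:T}(ii) applies with $\mu$ a multiple of
$|v|$, and gives $N\le C\epsilon(1+N)$. So $N\le2C\epsilon<1/2$. Since $|v|$ is
bounded below, this strict inequality shows that $S$ is open. Therefore
$1\in S$, and $y|dv_1|\le2C\epsilon|v_1|$, with $C$ independent of the
supports.

\underline{Step 2}. In general, multiply the data by compactly supported
cut-offs $\psi_n$ which have uniformly bounded norms $|\psi_n|_{0,z}$ and are
eventually equal to $1$ on each compact set. The corresponding solutions
$v^{(n)}$ satisfy both estimates uniformly. A subsequence converges in
$C^1_{loc}$. By dominated convergence the limit solves \eqref{eq:linear}, so it
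equals $v$, and it inherits the estimates.
\end{proof}

\subsection{Persistence of the Levi-flat hypersurface}\hfill

\begin{theorem}\label{thm:stability}
For every $\kappa\in(0,1)$ there is $\epsilon>0$ with the following property.
If $J$ is a complex structure on $V_3$ with $\|J-J_0\|_{C^3}\le\epsilon$, then
there is a topological embedding $\Phi:M_0\to V_1$, H\"older continuous with
exponent $1-\kappa$, which maps the leaves of $M_0$ to immersed
$J$-holomorphic curves.
\end{theorem}

\begin{proof}
For $s\in\RR$ consider the map
\[
u\mapsto T\big(y^{-2}E(z,s+u,y^2u_z)\big)
\]
on the ball $\|u\|\le1$. The bounds on $E$ are $G$-invariant. So by Lemma
\ref{lem:T}(i) this map has norm and Lipschitz constant at most $C\epsilon$,
uniformly in $s$. Let $u_s$ be its unique fixed point, and put $w_s=s+u_s$.
Then $\|u_s\|\le C\epsilon$ and $w_s$ solves \eqref{eq:leaf}. Its graph $L_s$
is a $C^1$ surface with complex tangent planes, hence a $J$-holomorphic curve.
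By uniqueness, the map $\Phi(z,s)=(z,w_s(z))$ is $\Gamma$-equivariant.

Let $\delta=s-s'>0$ and $v=w_s-w_{s'}$. We claim that
\begin{equation}\label{eq:holder}
\tfrac12\,\delta\min(1,\delta y)^{\kappa}\le|v(z)|
\le2\,\delta\min(1,\delta y)^{-\kappa}.
\end{equation}
This claim and all the bounds above are invariant under $G$, so we may assume
that $\delta=1$. Then $v=1+Tf$, where
\[
f=y^{-2}\big(E(z,w_s,y^2\partial_zw_s)-E(z,w_{s'},y^2\partial_zw_{s'})\big),
\qquad\|f\|'\le C\epsilon.
\]
We also have $f=y^{-1}\alpha_0v+\beta_0v_z$. Here $\alpha_0$ and $\beta_0$ are
the averages, over $\tau\in[0,1]$, of the real differentials $y^{-1}d_wE$ and
$d_pE$ evaluated along $\tau w_s+(1-\tau)w_{s'}$. Each of these interpolating
functions is a real constant plus a function of norm at most $C\epsilon$.
Hence $|\alpha_0|_{0,z},|\beta_0|_{0,z}\le C\epsilon$ for all $z$.

Choose a cut-off $\chi(y)$ equal to $1$ for $y\le1$ and to $0$ for $y\ge2$.
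Then $v$ solves \eqref{eq:linear} with $\alpha=\chi\alpha_0$,
$\beta=\chi\beta_0$ and $b=(1-\chi)f$. For small $\epsilon$, Lemma
\ref{lem:trap} gives $1/2\le|v|\le2$ on $\{y\ge1\}$ and $y|dv|\le\kappa|v|$
everywhere. Integrating downwards from $y=1$, we obtain \eqref{eq:holder}.

The upper bound in \eqref{eq:holder}, together with $\|u_s\|\le C\epsilon$,
shows that $\Phi$ is locally H\"older with exponent $1-\kappa$. The lower bound
shows that $\Phi$ is injective. Being equivariant, $\Phi$ descends to a
continuous injection of the compact manifold $M_0$ into $V_1$.
\end{proof}

\subsection{Convexity of the two sides}\hfill

The convexity of the two sides of the horizon has a complex counterpart, which
persists as well. We use the following case of a theorem of Hamilton \cite{Ha}:
a complex structure on a closed ball in $\CC^2$ which is $C^\infty$-close to
the standard one has holomorphic coordinates which are $C^\infty$-close to the
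standard ones.

\begin{proposition}\label{prop:convex}
Let $J$ be sufficiently $C^\infty$-close to $J_0$, and let $M=\Phi(M_0)$. Then
there is a continuous function $\varphi$ on $V_3\setminus M$ which is constant
outside $V_1$, tends to $+\infty$ at $M$, and is strictly plurisubharmonic near
$M$.
\end{proposition}

\begin{proof}
Fix a small $r\in(0,1/10)$ such that the $J_0$-Levi form of
$-\log y+y^2|w-s|^2$ is uniformly positive on the tube $\{y|w-s|\le2r\}$, for
all $s\in\RR$. Cover $\HH$ by small hyperbolic disks $D_j$ of equal radius and
bounded overlap. Let $\chi_j$ be a partition of unity with bounded derivatives,
supported in the concentric disks of half that radius.

Fix $s$. An element of $G$ moves the part of the tube over $D_j$ into a fixed
ball. In Hamilton's coordinates on this ball, $L_s$ is the graph of a small
holomorphic function. So $L_s$ has a $J$-holomorphic defining function $h_j$
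over $D_j$ such that $y(h_j-(w-s))$ is $C^2$-small, uniformly in $s$ and $j$.
On overlaps, $h_j/h_k$ is holomorphic and is close to $1$ away from $L_s$. By
the maximum principle and Cauchy's estimates, it is $C^2$-close to $1$ on the
part of $\{y|w-s|\le r\}$ lying over
$\operatorname{supp}\chi_j\cap\operatorname{supp}\chi_k$. On
$\{y|w-s|\le r\}\setminus L_s$ put
\[
\varphi_s=-\sum_j\chi_j\log|h_j|-\log y+y^2|w-s|^2 .
\]
Locally, the first term is the pluriharmonic function $-\log|h_k|$ plus a
$C^2$-small function. Hence the $J$-Levi form of $\varphi_s$ is uniformly
positive. Moreover,
\[
\varphi_s=-\log\big(y|w-w_s(z)|\big)+O(1)
\]
uniformly in $s$. In particular, there is a constant $C_0$ such that
$\varphi_s<C_0$ wherever $r/2\le y|w-s|\le r$.

At a point of $V_3\setminus M$, let $\varphi$ be the supremum of $C_0$ and of
the values of all the $\varphi_s$ at all the lifts of this point where they are
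defined. The functions $\max(C_0,\varphi_s)$, extended by $C_0$, are uniformly
Lipschitz over compact subsets of $V_3\setminus M$. So $\varphi$ is continuous.
It equals $C_0$ outside $V_1$ and tends to $+\infty$ at $M$. Where
$\varphi>C_0$, it is locally a supremum of functions with uniformly positive
Levi forms, hence it is strictly plurisubharmonic.
\end{proof}

\section{Levi-flat hypersurfaces in K3 surfaces}\label{sec:global}

\subsection{K3 surfaces with a horizon}\hfill

Fix $\kappa\in(0,1)$, and a $C^\infty$-open neighborhood $\mathcal N$ of $J_0$
in the space of complex structures on $V_3$ to which Theorem
\ref{thm:stability} and Proposition \ref{prop:convex} apply. We say that a K3
surface $X$ {\bfi has a horizon} if its complex structure pulls back to an
element of $\mathcal N$ under some smooth embedding $V_3\to X$.

Adding one point to each of the two ends $Q\to\pm\infty$ of $V$ gives a compact
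normal surface $Z$, a singular Inoue--Hirzebruch surface \cite{In}. Both added
points are cusps of type $x_1^2+x_2^3+x_3^7+x_1x_2x_3=0$. We need two known
results.

\begin{theorem}[Nakamura \cite{Nak}, Looijenga {\cite[Chapter III]{Lo}}]
\label{thm:NL}
There is a proper flat holomorphic family over a disk whose central fiber is
$Z$ and whose other fibers are K3 surfaces.
\end{theorem}

The {\bfi period plane} of a K3 surface $X$ is the oriented positive plane in
$H^2(X,\RR)$ spanned by the real and imaginary parts of a holomorphic $2$-form.
A marking of $X$ identifies it with a point of the space $\mathcal D$ of
oriented positive planes in $\Lambda_{K3}\otimes\RR$, where $\Lambda_{K3}$ is
the K3 lattice.

\begin{theorem}[Verbitsky {\cite[erratum]{Ve}}]\label{thm:V}
If a plane in $\mathcal D$ contains no non-zero rational vector, then its orbit
under $O(\Lambda_{K3})$ is dense in $\mathcal D$.
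\end{theorem}

\subsection{Global existence}\hfill

\begin{theorem}\label{thm:K3}
Let $X$ be a K3 surface whose period plane contains no non-zero rational
vector, and let $\kappa\in(0,1)$. Then $X$, as well as every sufficiently small
deformation of $X$, contains a topological Levi-flat hypersurface $M$ such
that:

{\rm(i)} $M$ is the image of the torus bundle $M_0$ under an embedding which
preserves leaves and is H\"older with exponent $1-\kappa$. Every leaf of $M$ is
dense, and $M$ has no invariant transverse measure.

{\rm(ii)} The complement of $M$ has two components, and each of them is a
proper modification of a Stein space at finitely many points. If the surface
contains no smooth rational curve, then both components are Stein.
\end{theorem}

\begin{proof}
Let $\mathcal U\subset\mathcal D$ be the set of periods of marked K3 surfaces
which have a horizon. It is invariant under $O(\Lambda_{K3})$, by change of
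marking. It is open, because having a horizon is preserved by small
deformations and the period map is a local isomorphism \cite[Chapter 6]{Hu}.
The family of Theorem \ref{thm:NL} is a submersion along the compact set
$V_3\subset Z$. So $V_3$ embeds smoothly in the nearby fibers, and the induced
complex structures converge to $J_0$ in $C^\infty$. Hence $\mathcal U$ is not
empty.

By Theorem \ref{thm:V}, the period of $X$ lies in $\mathcal U$. By the global
Torelli theorem, K3 surfaces with the same period are isomorphic
\cite[Chapter 7]{Hu}. So $X$ has a horizon, and so do its small deformations.
Now (i) follows from Theorem \ref{thm:stability} and the properties of $M_0$.

A K3 surface is simply connected and $M$ is a connected closed $3$-manifold.
By duality with $\ZZ/2$ coefficients, the complement of $M$ has exactly two
components. The function of Proposition \ref{prop:convex}, extended by a
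constant, is a continuous exhaustion of each component and is strictly
plurisubharmonic outside a compact set. By Narasimhan's solution of the Levi
problem \cite{Nar}, a manifold with such an exhaustion is a proper modification
of a Stein space at finitely many points. A contracted irreducible curve has
negative self-intersection, so on a K3 surface it is smooth and rational, by
adjunction. This proves (ii).
\end{proof}

\begin{corollary}\label{cor:proj}
In every moduli space of polarized K3 surfaces, the conclusions of Theorem
\ref{thm:K3} hold on an open dense subset of full measure. A very general
quartic in $\PP^3$ is the disjoint union of two Stein domains and a topological
Levi-flat hypersurface with dense leaves.
\end{corollary}

\begin{proof}
Let $h$ be the polarization. The positive planes in $h^\perp$ which contain a
given non-zero rational vector form a real analytic subset of positive
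codimension, and there are countably many such vectors. This gives the first
statement. A very general quartic has Picard number one, so it contains no
curve of negative self-intersection.
\end{proof}

\begin{remark}{\rm
We do not know whether every K3 surface has a horizon. Theorem \ref{thm:V} does
not apply when the period plane contains a non-zero rational vector.}
\end{remark}

\section{Rotation domains on projective K3 surfaces}\label{sec:fatou}

The notation of this section is independent of the previous ones. A smooth
surface $X\subset(\PP^1)^3$ of degree $(2,2,2)$ is a projective K3 surface.
Exchanging the two roots of its equation in one of the variables $x,y,z$
defines birational involutions $\sigma_x,\sigma_y,\sigma_z$, which are
automorphisms because $X$ is a K3 surface. The {\bfi Fatou set} of an
automorphism $f$ is the largest open set on which $(f^n)_{n\in\ZZ}$ is locally
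equicontinuous. Volume is measured by $\Omega\wedge\bar\Omega$, where $\Omega$
is a holomorphic $2$-form.

\begin{theorem}\label{thm:fatou}
For every $\epsilon>0$ there are a smooth real surface $X\subset(\PP^1)^3$ of
degree $(2,2,2)$ and two disjoint open sets $U_+,U_-\subset X$ such that
$f=\sigma_z\sigma_y\sigma_x$ has the following properties.

{\rm(i)} $f$ exchanges $U_+$ and $U_-$. Each of these sets is biholomorphic to
a product of two annuli, on which $f^2$ acts as a rotation whose orbits are
dense in real $2$-tori.

{\rm(ii)} $f$ has positive entropy and no dense orbit, and its Fatou set
contains $U_+\cup U_-$.

{\rm(iii)} $U_+\cup U_-$ contains $X(\RR)$, which consists of two tori, and
$\vol(U_+\cup U_-)\ge(1-\epsilon)\vol X$.
\end{theorem}

\subsection{An affine sphere with two trapped boxes}\hfill

Fix $N\ge3$. To each subset $S\subset\{x,y,z\}$ we attach a number $\nu_S$, with
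$\nu_\emptyset=0$. We choose the other seven numbers linearly independent over
$\mathbb Q$ and within $1/100$ of the following values:
\[
\nu_z\approx1,\quad \nu_x,\nu_y\approx N+\tfrac12,\quad
\nu_{xz},\nu_{yz}\approx N+1,\quad \nu_{xy}\approx4N,\quad
\nu_{xyz}\approx5N .
\]
Note that $\nu_S$ is strictly increasing with respect to inclusion. For
$m=(i,j,k)\in\{-1,0,1\}^3$, let $\nu(m)=\nu_S$, where $S$ is the set of
variables which occur in $x^iy^jz^k$. For small $t>0$ and $u,v\in\CC^*$, let
$X\subset(\PP^1)^3$ be the surface defined by
\[
P=\sum_{i,j,k=-1}^{1}t^{\nu(i,j,k)}\,u^{ik}v^{jk}\,x^iy^jz^k .
\]
It is invariant under $\iota(x,y,z)=(x^{-1},y^{-1},z^{-1})$, which commutes
with the three involutions. If $|u|=|v|=1$, it is also invariant under the real
structure $(x,y,z)\mapsto(1/\bar x,1/\bar y,\bar z)$, which commutes with
$\iota$ and with the involutions.

The affine picture behind this choice is as follows. As $t\to0$, the surface
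$X$ degenerates to the boundary of the convex polytope
$\{\xi\in\RR^3:\langle m,\xi\rangle\le\nu(m)\text{ for all }m\}$, which is a
singular integral affine sphere. Each involution exchanges the end points of
the chords parallel to one axis \cite{Fi}. The top and bottom faces are large
rectangles centered on the third axis. The involutions $\sigma_x,\sigma_y$
reflect each rectangle, and $\sigma_z$ exchanges the two. So an orbit never
leaves these boxes, and the return map is the identity. The phases $u,v$ are
invisible on the sphere, and they will rotate the tori lying over it.

We write $\nabla=(x\partial_x,y\partial_y,z\partial_z)$ and $L=\log(1/t)$.

\begin{lemma}\label{lem:smooth}
If $|u|=|v|=1$ and $t$ is small, then $X$ is smooth. On $X\cap(\CC^*)^3$, the
norm $|\nabla P|$ is at least an absolute constant $c>0$ times the largest
modulus of a term of $P$.
\end{lemma}

\begin{proof}
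Given $\xi\in\RR^3$, consider the exponents $m$ which maximize
$\langle m,\xi\rangle-\nu(m)$. Two of them cannot involve the same set of
variables, since their midpoint would involve fewer variables and give a larger
value. An integral affine relation among the maximizing exponents is also
satisfied by the numbers $\nu(m)$, so it is trivial by linear independence.
Hence the maximizing exponents are affinely independent.

A finite system of non-strict linear inequalities which has no solution still
has none after a small relaxation. So there is $\delta>0$ such that, for every
$\xi$, the exponents which come within $\delta$ of the maximum are affinely
independent. At a point of $(\CC^*)^3$, the corresponding terms of $P$ are
therefore determined linearly by their contribution to $(P,\nabla P)$, while
the other terms are at most $t^\delta$ times the largest one. There are finitely
many affinely independent sets of exponents, so the estimate follows.

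The same argument applies to the part of $P$ supported on any face of the cube
$[-1,1]^3$. So $X$ meets every torus orbit of $(\PP^1)^3$ transversally, and
hence it is smooth.
\end{proof}

\begin{lemma}\label{lem:return}
Let $|u|^2,|v|^2\in[1/2,2]$. For small $t$, the part of $X$ lying over the box
$\big|\log|x|\big|,\big|\log|y|\big|<(N-1)L$ consists of two disjoint graphs
$z=z_\pm(x,y)$, which are exchanged by $\iota$. Over the box with bound
$(N-1)L-2$, the map $h=\iota f$ takes the graph of $z_+$ into the graph of
$z_+$, and
\[
h(x,y)=\big(u^2x(1+o(1)),\ v^2y(1+o(1))\big)
\]
as $t\to0$, uniformly in $x,y,u,v$.
\end{lemma}

\begin{proof}
Write $P=P_1z+P_0+P_{-1}z^{-1}$. On the box we have $P_0=1+o(1)$ and
$P_{\pm1}=t^{\nu_z}(1+o(1))$. So the two roots are
$z_\pm=-t^{\mp\nu_z}(1+o(1))$, and $\iota$ exchanges their graphs. On the graph
of $z_+$, the coefficient of $x^{\pm1}$ in $P$ is
\[
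t^{\nu_x}+t^{\nu_{xz}}\big(u^{\pm1}z+u^{\mp1}z^{-1}\big)+O(t^{3N})
=t^{\nu_{xz}}u^{\pm1}z\,(1+o(1)).
\]
By Vieta's formula, $\sigma_x$ replaces $x$ by $u^{-2}x^{-1}(1+o(1))$. It does
not change $y$ or $z$, so the image is still on the graph of $z_+$. In the same
way, $\sigma_y$ replaces $y$ by $v^{-2}y^{-1}(1+o(1))$. Then $\sigma_z$ moves
the point to the graph of $z_-$, and $\iota$ brings it back while inverting $x$
and $y$.
\end{proof}

\subsection{Linearization on wide boxes}\hfill

Fix $\alpha\in\RR^2$ such that $|e^{2\pi ik\cdot\alpha}-1|\ge c_\alpha|k|^{-3}$
for some $c_\alpha>0$ and all $k\in\ZZ^2\setminus\{0\}$. Almost every $\alpha$
has this property. Put
\[
S_r=\{\theta\in\CC^2/\ZZ^2:|\im\theta_1|,|\im\theta_2|<r\},\qquad
B=\{a\in\CC^2:|a-\alpha|<1/10\}.
\]
The next lemma is the theorem of Arnold \cite{Ar}; see also \cite{He}. We
include the proof because we need a smallness condition which does not depend
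on $r$.

\begin{lemma}\label{lem:KAM}
There is $\epsilon_0>0$, depending only on $\alpha$, with the following
property. Let $r\ge3$ and $h_a(\theta)=\theta+a+\phi(\theta,a)$, where
$\phi:S_r\times B\to\CC^2$ is holomorphic, is real for real arguments, and
satisfies $|\phi|\le\epsilon_0$. Then there are a real $a\in B$ and a
holomorphic embedding $\Psi:S_{r-1}\to S_r$, whose image contains $S_{r-2}$,
such that $h_a(\Psi(\theta))=\Psi(\theta+\alpha)$.
\end{lemma}

\begin{proof}
Put $\epsilon_{n+1}=\epsilon_n^{4/3}$, $s_n=2^{-n}/20$, $r_0=r$ and
$r_{n+1}=r_n-4s_n$. Let $B_n$ be the ball of radius $\epsilon_n^{1/2}$ about
$\alpha$. Below, $C$ depends only on $\alpha$.

Suppose that $|\phi|\le\epsilon_n$ on $S_{r_n}\times B_n$, and let $[\phi](a)$
be the mean of $\phi$ over the real torus. The $k$-th Fourier coefficient of
$\phi$ is at most $\epsilon_ne^{-2\pi r_n(|k_1|+|k_2|)}$. So the equation
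\[
\psi(\theta+\alpha,a)-\psi(\theta,a)=\phi(\theta,a)-[\phi](a)
\]
has a solution of mean zero with $|\psi|\le Cs_n^{-5}\epsilon_n$ on
$S_{r_n-s_n}\times B_n$. Put $\Psi_n=\mathrm{id}+\psi$ and $a'=a+[\phi](a)$.
Omitting the argument $a$, we have
\[
h_a(\Psi_n(\theta))-\Psi_n(\theta+a')
=\big(\phi(\theta+\psi(\theta))-\phi(\theta)\big)
+\big(\psi(\theta+\alpha)-\psi(\theta+a')\big).
\]
By Cauchy's estimates, this is at most $Cs_n^{-6}\epsilon_n^{3/2}$ on
$S_{r_{n+1}}\times B_n$. If $\epsilon_0$ is small, $\Psi_n$ has a $2$-Lipschitz
inverse on $S_{r_n-3s_n}$, and therefore
\[
\Psi_n^{-1}h_a\Psi_n(\theta)=\theta+a'+\phi',\qquad|\phi'|\le\epsilon_{n+1}.
\]
Since $|[\phi]|\le\epsilon_n$ on $B_n$, the map $a\mapsto a'$ has a
$2$-Lipschitz holomorphic inverse $B_{n+1}\to B_n$, which moves points by at
most $\epsilon_n$. We take $a'$ as the new parameter and repeat. Every step
preserves reality.

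For each $n$, the images of $\alpha$ under the composed maps $B_k\to B_n$
converge, as $k\to\infty$, to a real parameter $a_n$, and $a_n\to\alpha$. For
these parameters, the maps $\Psi_0\circ\dots\circ\Psi_n$ converge on
$S_{r-1/2}$ to a map $\Psi$ with $h_{a_0}(\Psi(\theta))=\Psi(\theta+\alpha)$.
We have $|\Psi-\mathrm{id}|\le C\sum s_n^{-5}\epsilon_n$, which is as small as
we wish. By Cauchy's estimates, $\Psi$ is then injective on $S_{r-1}$, and
$\Psi(S_{r-1})\supset S_{r-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fatou}}\hfill

(i) Write $(x,y)=(e^{2\pi i\theta_1},e^{2\pi i\theta_2})$ and
$(u,v)=(e^{\pi ia_1},e^{\pi ia_2})$ with $a\in B$, and let $2\pi r=(N-1)L-2$.
By Lemma \ref{lem:return}, the map $h$ on the graph of $z_+$ has the form
$\theta+a+\phi(\theta,a)$ on $S_r\times B$, where $\phi\to0$ uniformly as
$t\to0$. The real structure shows that $\phi$ is real for real arguments. For
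small $t$, Lemma \ref{lem:KAM} gives a real parameter $a$ and an embedding
$\Psi$. For this parameter $|u|=|v|=1$, so $X$ is real, and it is smooth by
Lemma \ref{lem:smooth}.

Let $U_+$ be the graph of $z_+$ over $\Psi(S_{r-1})$, and let
$U_-=\iota(U_+)$. Since $\iota$ commutes with $h$ and $f=\iota h$, the map $f$
exchanges $U_+$ and $U_-$. The map $f^2=h^2$ is conjugate on each of them to the
translation by $2\alpha$ on $S_{r-1}$.

(ii) By (i), $U_+\cup U_-$ lies in the Fatou set. A dense orbit would enter
$U_+$, and it would then be contained in two real tori, which is absurd. An
automorphism of zero entropy of a projective K3 surface has an iterate which is
either the identity or preserves every fiber of an elliptic fibration
\cite{Ca1,Ca2}. Each of its orbits is thus contained in an algebraic curve. But
an orbit of $f^2$ in $U_+$ is dense in a totally real $2$-torus, which lies in
no complex curve. So $f$ has positive entropy.

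(iii) Real points satisfy $|x|=|y|=1$. There the two roots $z_\pm$ have
different moduli, so both are real. Hence $X(\RR)$ consists of two tori, and
these lie in $U_+\cup U_-$.

It remains to estimate the volume. From now on $c$ and $C$ are absolute
constants, and $t$ is small depending on $N$ and the $\nu_S$. Let $\Omega$ be
the residue of $P^{-1}\,d\log x\wedge d\log y\wedge d\log z$. Put
$\xi=(\log|x|,\log|y|,\log|z|)$ and $\rho=\max(|\xi_1|,|\xi_2|)$. The set
$U_+\cup U_-$ contains every point of $X$ with $\rho\le(N-2)L$, and
$|z\partial_zP|=1+o(1)$ at these points. So
\[
\vol(U_+\cup U_-)\ge cN^2L^2 .
\]

Let $\mu(\xi)=\max_{m\ne0}\big(\langle m,\xi\rangle-\nu(m)L\big)$. The constant
term of $P$ is $1$, so $\mu\ge-\log26$ on $X\cap(\CC^*)^3$. Up to a constant
factor, $\Omega\wedge\bar\Omega$ is $|\nabla P|^{-2}$ times the Euclidean
volume of $X$ in logarithmic coordinates. The Euclidean volume of the part of
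$X$ over a unit cube in the $\xi$-space is at most $C$, since it is the sum of
the volumes of three coordinate projections, each of degree at most two. By
Lemma \ref{lem:smooth}, a cube on which $\mu$ takes a value in $[n,n+1]$
therefore contributes at most $Ce^{-2n}$ to $\vol X$.

Fix an integer $n\ge-4$. We count the cubes of the unit lattice which meet
$\{n\le\mu\le n+1,\ \rho\ge(N-2)L\}$. By symmetry we work in the positive
octant. These cubes lie in the region
\[
\xi_3\le2L+|n|+C,\qquad (N-2)L-C\le\rho\le(N+1)L+|n|+C .
\]
The projection of this region along $(1,1,1)$ has area at most
$C(NL+|n|)(L+|n|)$. The function $\mu$ increases at rate at least $1$ in the
direction $(1,1,1)$, and $|\mu-n|\le C$ on our cubes. So their number is at
most $C(NL+|n|)(L+|n|)$. Summing over $n$, we get
\[
\vol\big(X\setminus(U_+\cup U_-)\big)\le CNL^2 .
\]
The complement of $U_+\cup U_-$ thus carries a fraction at most $C/N$ of the
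volume, and it suffices to choose $N>C/\epsilon$. \hfill$\square$

\begin{remark}{\rm
The measure of maximal entropy of $f$ is ergodic \cite{Ca1}, so it gives no
mass to $U_+\cup U_-$. Its support therefore carries at most a fraction
$\epsilon$ of the volume. There is no conflict with the absence of Siegel disks
proved in \cite{Mc}, because $U_+$ and $U_-$ contain no periodic point.}
\end{remark}

\end{document}
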